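\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\IN}{\mathbb N}\newcommand{\IC}{\mathbb C}
\newcommand{\CK}{\mathcal K}\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}\newcommand{\CO}{\mathcal O}
\newcommand{\CH}{\mathcal H}\newcommand{\CB}{\mathcal B}
\newcommand{\CS}{\mathcal S}\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}\newcommand{\CZ}{\mathcal Z}
\newcommand{\bd}{\mathbf d}\newcommand{\eins}{\mathbf 1}
\newcommand{\eps}{\varepsilon}\renewcommand{\phi}{\varphi}
\newcommand{\id}{\operatorname{id}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\rprod}{{\textstyle\prod_\infty}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
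\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem*{notae}{Notation}
\newtheorem{rem}[theorem]{Remark}

\title{Approximate left-inverses and Sakai's corona problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sakai asked whether a separable, simple, non-unital \cstar-algebra is determined by its corona. We prove in ZFC that the answer is affirmative for the compact operators, which confirms a conjecture of Farah. We also prove that it is affirmative for every $\CO_\infty$-stable algebra, without assuming nuclearity, exactness or the UCT. The main step is that isomorphisms of coronas automatically preserve a tensor norm that is defined through multiplier algebras. Together with quantum expanders, this turns an isomorphism of coronas into sequentially split $*$-homomorphisms.
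\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\noindent
The corona $\CQ(A)=\CM(A)/A$ of a non-unital \cstar-algebra is formed by discarding $A$, and it is not clear how much of $A$ it remembers. A question attributed to Sakai in \cite{Elliott} asks whether separable, simple, non-unital \cstar-algebras with isomorphic coronas are isomorphic; see \cite[Question 4.19]{FGVV}. Elliott answered it for matroid algebras \cite{Elliott}. The difficulty is that an isomorphism of coronas need not lift in any useful way. Forcing axioms provide liftings and lead to rigidity theorems \cite{MV,Vignati}, but the Continuum Hypothesis produces many automorphisms without such liftings \cite{PW,CF}.

Much less is known in ZFC, even for the Calkin algebra $\CQ(\CK)$. Farah \cite{Farah} used property (T) to prove that $\CQ(\CK)\not\cong\CQ(\CO_\infty\otimes\CK)$, and conjectured that $\CK$ is the only separable, simple \cstar-algebra whose corona is the Calkin algebra \cite[Section 6]{Farah}. Farah and Szab\'o \cite{FS} then showed that absorption of a strongly self-absorbing \cstar-algebra can be read off from the stable corona. They deduced that a counterexample to the conjecture cannot be $\CZ$-stable, and that distinct strongly self-absorbing \cstar-algebras have distinct stable coronas. These two papers are the closest predecessors of the present one. We prove the conjecture, and answer Sakai's question for all $\CO_\infty$-stable algebras.

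\begin{thmA}
Let $B$ be a $\sigma$-unital, simple \cstar-algebra. If $\CQ(B)$ is isomorphic to the Calkin algebra, then $B\cong\CK$.
\end{thmA}

\begin{thmB}
Let $A$ and $B$ be separable, simple, non-unital \cstar-algebras, and assume that $A\cong A\otimes\CO_\infty$. If $\CQ(A)\cong\CQ(B)$, then $A\cong B$.
\end{thmB}

If both algebras are Kirchberg algebras satisfying the UCT, then Theorem B follows from the Kirchberg--Phillips theorem, because the corona remembers $K$-theory. In general there is no classification theorem to appeal to. For instance, Theorem B covers $\mathrm C^*_r(\mathbb F_2)\otimes\CO_\infty\otimes\CK$, and all separable, simple, non-unital, $\CO_2$-stable algebras, which need not be exact and have no $K$-theory. We do not answer Sakai's question for the remaining simple \cstar-algebras, although \ref{permanence} gives some information about them.

We use a notion due to Barlak and Szab\'o \cite{BS}. They call a $*$-homomorphism $A\to C$ sequentially split if it has a left-inverse with values in the sequence algebra $A_\infty$, and use this approximate left-inverse to carry structure from $C$ back to $A$. For inclusions with the Rokhlin property, they obtain it by cutting down with a Rokhlin projection \cite[Section 4.2]{BS}. We also cut down with a projection. It does not lie in the corona, but in a tensor product of the corona with $\prod_nM_{d_n}$. Projections of this kind go back to Wassermann \cite{Wassermann}. Related spectral gap arguments were applied to extensions in \cite{MT} and to central sequences of coronas in \cite{Farah,FS}.

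The paper is organized as follows. The first section collects notation and standard facts. In the second section, we consider the norm on $\CQ(A)\odot D$ inherited from $(\CM(A)\otimes D)/(A\otimes D)$. Its definition refers to $\CM(A)$, but we show that it is preserved by every isomorphism between coronas of $\sigma$-unital, simple, non-elementary \cstar-algebras (cf.\ Theorem \ref{isometry}). This replaces the lifting theorems that are unavailable in ZFC.

In the third section, we realize $A_\infty$ as a corner in such a tensor product of $\CQ(A\otimes\CK)$. An isomorphism of stable coronas then induces maps between sequence algebras in both directions, and we show that they are inverse to each other up to equivalence (cf.\ Theorem \ref{left-inverse}).

The fourth section contains the applications. We first prove Theorem A. We then obtain a sequentially split $*$-homomorphism from any isomorphism $\CQ(A\otimes\CK)\cong\CQ(B)$, for $A$ unital, and deduce permanence properties. Finally, in the $\CO_\infty$-stable case, we show that the maps between sequence algebras are equivalent to constant ones, which leads to Theorem B.

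\section{Preliminaries}

\begin{notae}
\begin{itemize}[leftmargin=*]
\item We write $\odot$ and $\otimes$ for the algebraic and the minimal tensor product, $\CK=\CK(\ell^2)$, and $|x|^2=x^*x$. We often abbreviate $m\otimes\eins$ and $\eins\otimes m$ to $m$.
\item We write $\rprod C_n=\prod_nC_n/\bigoplus_nC_n$ and $A_\infty=\rprod A$. The central projection given by $Y\subset\IN$ is denoted by $\eins_Y$.
\item We set $\Omega_d=d^{-1/2}\sum_{i=1}^de_i\otimes e_i\in\IC^d\otimes\IC^d$. The Schmidt rank of $\xi\in\CH\otimes\IC^d$ is the least dimension of a subspace $V$ with $\xi\in\CH\otimes V$.
\item Every $\sigma$-unital \cstar-algebra comes with a fixed strictly positive contraction, denoted by $a_0$.
\end{itemize}
\end{notae}

\begin{defi}[cf.\ {\cite[2.1]{BS}}]
A $*$-homomorphism $\phi:A\to C$ is sequentially split if there is a $*$-homomorphism $\psi:C\to A_\infty$ such that $\psi\circ\phi$ is the embedding by constant sequences. Such a map $\psi$ is an approximate left-inverse for $\phi$.
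\end{defi}

\begin{defi}
Let $C$ be unital and let $\alpha,\beta:C\to E$ be $*$-homomorphisms, not necessarily unital. We write $\alpha\precsim\beta$ if there is a contraction $v\in E$ with $v^*\beta(c)v=\alpha(c)$ for all $c$. After replacing $v$ by $\beta(\eins)v$, one has $v^*v=\alpha(\eins)$ and $\beta(c)v=v\alpha(c)$. If one can also arrange $vv^*=\beta(\eins)$, then we call $\alpha$ and $\beta$ equivalent and write $\alpha\sim\beta$.
\end{defi}

Both relations are preserved under composition with $*$-homomorphisms.

\begin{lemma}\label{subsequences}
Let $C$ be separable and unital, and let $\alpha,\beta:C\to\rprod E_n$ be $*$-homomorphisms. If every infinite subset of $\IN$ contains an infinite set $Y$ with $\eins_Y\alpha\sim\eins_Y\beta$, then $\alpha\sim\beta$.
\end{lemma}
\begin{proof}
Let $(c_t)_t$ be dense in the unit ball of $C$, and represent $\alpha(c_t),\beta(c_t)$ by contractions $\alpha_{t,n},\beta_{t,n}$. Let $\eta_n$ be the infimum, over contractions $v\in E_n$, of
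\[
\sum_t2^{-t}\big(\|v^*\beta_{t,n}v-\alpha_{t,n}\|+\|v\alpha_{t,n}v^*-\beta_{t,n}\|\big).
\]
Then $\eins_Y\alpha\sim\eins_Y\beta$ if and only if $\eta_n\to0$ along $Y$. The claim follows.
\end{proof}

\begin{defi}
A bounded, countable family $(z_i)$ in a $\sigma$-unital \cstar-algebra $A$ is called sparse if $z_i^*z_j=z_iz_j^*=0$ for $i\ne j$ and $\sum_i(\|a_0z_i\|+\|z_ia_0\|)<\infty$.
\end{defi}

\begin{rem}\label{sparse}
The sum of a sparse family converges strictly in $\CM(A)$, in any order. It has norm $\sup_i\|z_i\|$, and its image in $\CQ(A)$ has norm $\limsup_i\|z_i\|$.

If $A$ is non-unital, then $0$ is an accumulation point of the spectrum of $a_0$. Applying disjointly supported bump functions to $a_0$, we get a sparse sequence of positive contractions $f_i$ such that each of the hereditary subalgebras $C_i=\{c\in A\mid f_ic=cf_i=c\}$ is non-zero.
\end{rem}

\begin{defi}
Throughout, $D$ denotes a product $\prod_nM_{d_n}$ of matrix algebras. An element $x\in\CM(A)\otimes D$ has coordinates $x_n\in\CM(A)\otimes M_{d_n}$, and $\|x\|=\sup_n\|x_n\|$. We set
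\[
\CQ(A;D)=(\CM(A)\otimes D)/(A\otimes D).
\]
This is a completion of $\CQ(A)\odot D$. We call its norm the essential norm and denote it by $\|\cdot\|_\ess$, also when it is applied to representatives. Each coordinate induces a $*$-homomorphism $\CQ(A;D)\to\CQ(A)\otimes M_{d_n}$.
\end{defi}

\begin{lemma}\label{blocks}
Let $A$ be $\sigma$-unital and $r\geq0$. For $j\geq1$, let $S_j\subset\CM(A)$ be finite and let $x^{(j)}\in\CM(A)\otimes D$ satisfy $\|x^{(j)}\|_\ess>r$. Then there is a sparse sequence of positive contractions $c_j\in A$ with $\|c_j^3x^{(j)}c_j^3\|>r$ and $\|[c_j,s]\|\le4^{-j}$ for $s\in S_j$.
\end{lemma}
\begin{proof}
Take an approximate unit $(e_m)$ with $e_{m+1}e_m=e_m$ that is quasicentral for $\bigcup_jS_j$. The norm is strictly lower semicontinuous, so for each $m$,
\[
\liminf_{l\to\infty}\|(e_l-e_m)^3x^{(j)}(e_l-e_m)^3\|\ge\|(\eins-e_m)^3x^{(j)}(\eins-e_m)^3\|>r.
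\]
Set $c_j=e_{l_j}-e_{m_j}$, where $m_1<l_1<m_2<\dots$ grow sufficiently fast.
\end{proof}

\begin{rem}\label{simple}
Let $A$ be simple and non-elementary, and let it act irreducibly on $\CH$. Then $A$ contains no non-zero compact operator. Hence $\overline{C\CH}$ is infinite-dimensional for every non-zero hereditary subalgebra $C$, and the norm of an element of $A\otimes M_d$ equals its distance from the compact operators.

By Kadison's transitivity theorem, an isometry between finite-dimensional subspaces of $\CH$ is the restriction of a contraction in $A$. Likewise, given two orthogonal finite-dimensional subspaces, some positive contraction in $A$ vanishes on the first and is the identity on the second. By a lemma of Glimm, there is a non-zero $*$-homomorphism $C_0((0,1],M_d)\to C$ for every $d$; see \cite[4.10]{KR}.
\end{rem}

We also need the existence of quantum expanders.

\begin{theorem}[cf.\ \cite{Hastings,Pisier}]\label{expanders}
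There are $k\geq3$, $\lambda<1$ and, for every $d\geq1$, unitaries $u_{1,d},\dots,u_{k,d}\in M_d$ such that
\[
\Big\|\frac1k\sum_{j=1}^ku_{j,d}\,x\,u_{j,d}^*\Big\|_2\le\lambda\|x\|_2\quad\text{for all $x\in M_d$ of trace zero.}
\]
\end{theorem}

The cited papers give this for all large $d$. For the finitely many other $d$, take a generating tuple that contains $\eins$ and increase $\lambda$. We fix these unitaries for the rest of the paper. Their entrywise conjugates $\bar u_{j,d}$ satisfy $(u_{j,d}\otimes\bar u_{j,d})\Omega_d=\Omega_d$.

\section{Isomorphisms of coronas: The essential norm}

\noindent
An isomorphism of coronas preserves the norm of each coordinate in $\CQ(A)\otimes M_{d_n}$. The essential norm can exceed all of these norms. We will repeat the relevant pieces of an element infinitely often, so that single coordinates detect them, and afterwards remove all but finitely many repetitions of each piece. The repetitions come from the following variant of excision (cf.\ \cite{AAP}).

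\begin{lemma}\label{splitting}
Let $A$ be simple and non-elementary, $C\subset A$ a non-zero hereditary subalgebra and $\delta>0$. Let $y=\sum_sy_s\otimes\alpha_s\in A\otimes M_d$ be a finite sum with $\|y\|>r$. Then there are contractions $a\in\overline{AC}$ and $a'\in A$ with
\[
a^*a'=0,\qquad\|a^*ya\|>r,\qquad\|a'^*ya'\|>r,
\]
and such that $\|a^*y_sa'\|\le\delta$ and $\|a'^*y_sa\|\le\delta$ for all $s$.
\end{lemma}
\begin{proof}
By adding terms with $\alpha_s=0$, we may assume that the set $\{y_s\}$ is self-adjoint. Let $A$ act irreducibly on $\CH$. Choose a finite-dimensional subspace $E'$ such that the compression of $y$ to $E'\otimes\IC^d$ has norm greater than $r$, and set $E''=E'+\sum_sy_sE'$. By \ref{simple}, there is a finite-dimensional subspace $E\perp E''$ with the same property as $E'$. Choose a positive contraction $b\in A$ that vanishes on $E$ and is the identity on $E''$. Choose also a contraction $t\in\overline{AC}$ that maps a subspace of $\overline{C\CH}$ isometrically onto $E$; here we use transitivity for both $A$ and $C$.

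Let $0<\eta<1/2$. Take continuous functions $f,g:[0,\infty)\to[0,1]$ such that $f(1)=g(0)=1$, $f$ vanishes on $[0,1/2]$, and $g$ vanishes on $[\eta,\infty)$. Set
\[
z=\sum_s|(\eins-b)y_sf(b)|^2,\qquad a=g(b)t,\qquad a'=f(b)g(z).
\]
Then $a^*a'=0$. Since $z$ vanishes on $E'$, the element $a'$ is the identity on $E'$. Also, $g(b)$ is the identity on $E$. This gives the two lower bounds. Writing $y_s=by_s+(\eins-b)y_s$, we get $\|a^*y_sa'\|\le\eta\|y_s\|+\sqrt\eta$. This is at most $\delta$ for small $\eta$, and the last estimate follows by taking adjoints.
\end{proof}

Fix continuous functions $g_j:[0,1]\to[0,1]$ that equal $1$ near $0$ and vanish on $[2^{-j},1]$.

\begin{lemma}\label{annihilator}
Let $B$ be $\sigma$-unital, $h\in\CQ(B)$ a positive contraction, $y\in\CQ(B)\odot D$ and $r\geq0$. Assume that $\|g_j(h)yg_j(h)\|_\ess>r$ for all $j$. Then there is a contraction $w\in\CQ(B)$ with $hw=0$ and $\|w^*yw\|_\ess\ge r$.
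\end{lemma}
\begin{proof}
Lift $h$ to a positive contraction and $y$ to $\CM(B)\odot D$, keeping the names. Apply \ref{blocks} to $x^{(j)}=g_j(h)yg_j(h)$ and $S_j=\{h,g_j(h)\}$, and set $w=\sum_jc_jg_j(h)c_j$. As $\|hc_jg_j(h)c_j\|\le4^{-j}+2^{-j}$, we have $hw\in B$. Moreover, $\|wc_j-g_j(h)c_j^3\|\le4^{-j}$, and $\|c_jb\|\to0$ for all $b\in B\otimes D$. Therefore $\|w^*yw\|_\ess\ge\limsup_j\|c_jw^*ywc_j\|\ge r$.
\end{proof}

\begin{theorem}\label{isometry}
Let $A$ and $B$ be $\sigma$-unital and non-unital, and let $\Phi:\CQ(A)\to\CQ(B)$ be an isomorphism. If $A$ is simple and non-elementary, then
\[
\|x\|_\ess\le\|(\Phi\odot\id)(x)\|_\ess\quad\text{for all }x\in\CQ(A)\odot D.
\]
If $B$ is also simple and non-elementary, then $\Phi\odot\id$ extends to an isomorphism $\Phi_D:\CQ(A;D)\to\CQ(B;D)$.
\end{theorem}
\begin{proof}
The second statement follows by applying the first to $\Phi$ and $\Phi^{-1}$. For the first, we write $\Phi$ also for $\Phi\odot\id$ and for its composition with the quotient map. Let $x=\sum_sx_s\otimes\alpha_s\in\CM(A)\odot D$ and $0\le r<r'<\|x\|_\ess$. We show that $\|\Phi(x)\|_\ess\ge r$.

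\emph{Step 1: Repetition.} By \ref{blocks}, there are a sparse sequence of positive contractions $c_j$ and indices $n_j$ such that
\begin{equation}\label{eq:cj}
\|c_jx_{n_j}c_j\|>r',\qquad\|c_ix_sc_j\|\le2^{-i-j}\quad(i\ne j).
\end{equation}
Here $x_{n_j}$ is the $n_j$-th coordinate of $x$. Choose $f_{j,l}$ and $C_{j,l}$ as in \ref{sparse}, indexed by pairs $j,l\geq1$.

Fix $j$ and set $c_{j,1}=c_j$. Given $c_{j,l}$, apply \ref{splitting} to $c_{j,l}^*x_{n_j}c_{j,l}$, with coefficients $c_{j,l}^*x_sc_{j,l}$, bound $r'$, subalgebra $C_{j,l}$ and $\delta=2^{-j-l}$. Call the resulting contractions $a_l,a_l'$, and set
\[
v_{j,l}=c_{j,l}a_l,\qquad c_{j,l+1}=c_{j,l}a'_l.
\]
Then $v_{j,l}f_{j,l}=v_{j,l}$ and $\|v_{j,l}^*x_{n_j}v_{j,l}\|>r'$ for all $l$.

For $L\geq1$, define $b_{L+1}=0$ and $b_l=a_l+a_l'b_{l+1}$ for $l\le L$. The two summands have orthogonal ranges and orthogonal supports, so each $b_l$ is a contraction. We have $\sum_{i=l}^Lv_{j,i}=c_{j,l}b_l$. Hence $V_{j,L}=\sum_{l\le L}v_{j,l}=c_jb_1$ is a contraction, and $v_{j,l}^*x_s\sum_{i=l+1}^Lv_{j,i}=a_l^*c_{j,l}^*x_sc_{j,l}a_l'b_{l+1}$ has norm at most $2^{-j-l}$. The terms in the opposite order satisfy the same bound. Thus
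\begin{equation}\label{eq:diag}
\Big\|V_{j,L}^*x_sV_{j,L}-\sum_{l\le L}v_{j,l}^*x_sv_{j,l}\Big\|\le2^{1-j}\quad\text{for all }L.
\end{equation}

\emph{Step 2: Transfer to $B$.} Using sums of sparse families, define
\[
y_s=\sum_{j,l}v_{j,l}^*x_sv_{j,l},\qquad y=\sum_sy_s\otimes\alpha_s,\qquad h=\sum_{j,l}2^{-j}f_{j,l}.
\]
Note that $v_{j,l}h=2^{-j}v_{j,l}$. Given $i$, choose $j$ with $g_i(2^{-j})=1$. The $n_j$-th coordinate of $g_i(h)yg_i(h)$ is the sum of a sparse family with infinitely many terms of norm greater than $r'$. So it has norm at least $r'$ in $\CQ(A)\otimes M_{d_{n_j}}$. This norm is preserved by $\Phi$, and hence $\|\Phi(g_i(h)yg_i(h))\|_\ess>r$. By \ref{annihilator} and the surjectivity of $\Phi$, there is a contraction $w\in\CM(A)$ with
\[
hw\in A\qquad\text{and}\qquad\|\Phi(w^*yw)\|_\ess\ge r.
\]

\emph{Step 3: Truncation.} For fixed $j$, the tails $t_{s,j,L}=\sum_{l>L}v_{j,l}^*x_sv_{j,l}$ tend strictly to zero as $L\to\infty$. So $t_{s,j,L}w=2^jt_{s,j,L}hw$ lies in $A$ and tends to zero in norm. Choose $L_j$ with $\|t_{s,j,L_j}w\|\le2^{-j}$ for all $s$. The sequence $(V_{j,L_j})_j$ is sparse, and its sum $V$ is a contraction. Modulo $A$, we obtain
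\[
w^*y_sw\equiv w^*\Big(\sum_j\sum_{l\le L_j}v_{j,l}^*x_sv_{j,l}\Big)w\equiv w^*V^*x_sVw.
\]
Indeed, both differences are absolutely convergent sums of elements of $A$, the first by the choice of $L_j$ and the second by \eqref{eq:cj} and \eqref{eq:diag}. It follows that
\[
r\le\|\Phi(Vw)^*\Phi(x)\Phi(Vw)\|_\ess\le\|\Phi(x)\|_\ess.\qedhere
\]
\end{proof}

\section{Isomorphisms of coronas: Approximate left-inverses}

\noindent
We begin by describing the almost invariant vectors of the unitaries from \ref{expanders}, with coefficients in an arbitrary \cstar-algebra.

\begin{nota}
Let $W=(W_1,\dots,W_d)$ be a row with $W_i\in M_{1,m}(\CM(B))$. We view it as an operator $B^m\otimes\IC^d\to B$ and set
\[
W^\flat=(W\otimes\eins_d)(\eins_m\otimes\Omega_d):B^m\to B\otimes\IC^d.
\]
This is the column with entries $d^{-1/2}W_i$.
\end{nota}

\begin{lemma}\label{straightening}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all $B$, $d$ and $m$. Let $t\in M_{d,m}(B)$ be a partial isometry and $U_1,\dots,U_k\in\CM(B)$ contractions with $\|(U_j\otimes\bar u_{j,d})t-t\|\le\delta$ for all $j$. Then there is a contraction $W\in M_{1,md}(B)$ with $\|W^\flat-t\|\le\eps$.
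\end{lemma}
\begin{proof}
Set $\delta_1=2\sqrt\delta/(1-\lambda)$ and choose $\delta$ with $\delta_1+\sqrt{2\delta_1}<\eps$. Write $u_j=u_{j,d}$, $C=M_m(B)$ and $p=t^*t$, which we may assume to be non-zero. Let $T$ be the row with $T^\flat=t$. Then $(U_jTu_j^*)^\flat=(U_j\otimes\bar u_j)t$. We regard $M_{1,md}(B)$ as the first row of $C\otimes M_d$. Let $\mathcal W$ be the convex set of contractions $W\in M_{1,md}(B)$ with $W=W(p\otimes\eins)$.

Fix a state $\phi$ on $C$ with $\phi(p)=1$. We claim that $\phi(|W^\flat-t|^2)<\eps^2$ for some $W\in\mathcal W$. We use the standard form of a von Neumann algebra $N$; see \cite{Haagerup}. For $\eta\in L^2(N)$, let $\rho_\eta(x)=\langle\eta x,\eta\rangle$. There is a unique vector $|\eta|$ in the positive cone with $\rho_{|\eta|}=\rho_\eta$, and $\eta=v|\eta|$ for a partial isometry $v\in N$. For $\eta,\eta'$ in the unit ball,
\begin{equation}\label{eq:PS}
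\big\||\eta|-|\eta'|\big\|^2\le\|\rho_\eta-\rho_{\eta'}\|\le2\|\eta-\eta'\|.
\end{equation}

Take $N=C^{**}\otimes M_d$, so that $L^2(N)=L^2(C^{**})\otimes L^2(M_d)$ with the normalized trace on $M_d$. Let $\xi\in L^2(C^{**})$ be the positive vector representing $\phi$. Every row $R$ satisfies $\|R(\xi\otimes\eins)\|^2=\phi(|R^\flat|^2)$. Since $u_j$ commutes with $\xi\otimes\eins$, the unit vector $\zeta=T(\xi\otimes\eins)$ satisfies $\|U_j\zeta-\zeta u_j\|\le\delta$. The functional $\rho_\zeta-\rho_{U_j\zeta}$ is positive and has norm $1-\|U_j\zeta\|^2\le2\delta$. Hence $\|\rho_\zeta-\rho_{\zeta u_j}\|\le4\delta$. As $|\zeta u_j|=u_j^*|\zeta|u_j$, it follows from \eqref{eq:PS} that
\[
\big\|u_j^*|\zeta|u_j-|\zeta|\big\|\le2\sqrt\delta.
\]
The Haar average of $u|\zeta|u^*$ over the unitaries $u\in M_d$ has the form $\xi'\otimes\eins$ with $\xi'$ positive. By \ref{expanders}, it is within $\delta_1$ of $|\zeta|$. For $x\in C^{**}$ we have $\rho_\zeta(x\otimes\eins)=\langle p\xi x,\xi\rangle=\rho_\xi(x)$. So $\|\rho_\xi-\rho_{\xi'}\|\le2\delta_1$ and $\|\xi-\xi'\|\le\sqrt{2\delta_1}$. Writing $\zeta=v|\zeta|$, we get $\|(T-v)(\xi\otimes\eins)\|<\eps$. By Kaplansky's density theorem, we may replace $v$ by a contraction in $C\otimes M_d$. Cutting it down to its first row and multiplying it on the right by $p\otimes\eins$ does not increase the distance. This proves the claim.

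The map $W\mapsto|W^\flat-t|^2$ is operator convex. Hence the self-adjoint elements of $pCp$ that dominate $|W^\flat-t|^2$ for some $W\in\mathcal W$ form a convex set. If it were disjoint from the open convex set of self-adjoint elements with spectrum in $(-\infty,\eps^2)$, then the Hahn--Banach theorem would give a state contradicting the claim.
\end{proof}

\begin{cor}\label{schmidt}
There is $\gamma\in(0,1-\lambda)$ with the following property. Let $U_1,\dots,U_k$ be contractions on a Hilbert space $\CH$, and set $X=\frac1k\re\sum_jU_j\otimes\bar u_{j,d}$. Then every unit vector $\xi$ with $\langle X\xi,\xi\rangle>1-\gamma$ has distance more than $1/8$ from every vector of Schmidt rank at most $d/2$. In particular,
\begin{equation}\label{eq:gap}
\frac1k\re\sum_ju_{j,d'}\otimes\bar u_{j,d}\le1-\gamma\quad\text{if $d'\le d/2$ or $d\le d'/2$.}
\end{equation}
\end{cor}
\begin{proof}
Take $\delta$ from \ref{straightening} for $\eps=1/8$, and choose $\gamma$ with $2k\gamma\le\delta^2$. Then $\|(U_j\otimes\bar u_{j,d})\xi-\xi\|\le\delta$. Apply \ref{straightening} with $B=\CK(\CH)$, $m=1$ and a rank one partial isometry with range $\IC\xi$. This gives a contraction $W_0:\IC^d\to\CH$ with $\|\xi-(W_0\otimes\eins)\Omega_d\|\le1/8$. For a projection $e\in M_d$ of rank at most $d/2$, we get $\|(\eins\otimes e)\xi\|\le1/8+1/\sqrt2<7/8$. This proves the first statement, and with it \eqref{eq:gap} for $d'\le d/2$. The other case follows by conjugating and flipping the tensor factors.
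\end{proof}

Next we single out an ideal of $\CQ(B;D)$ that embeds into a sequence algebra.

\begin{nota}
Let $\CN(B;D)$ be the ideal of all $x\in\CM(B)\otimes D$ such that $x_n\in B\otimes M_{d_n}$ for all $n$, and $\|bx_n\|+\|x_nb\|\to0$ for all $b\in B$. Let $\CG(B;D)$ be its image in $\CQ(B;D)$. An approximate unit of $B$ is one for $B\otimes D$, and so
\[
\CN(B;D)\cap(B\otimes D)=\bigoplus_nB\otimes M_{d_n}.
\]
Taking coordinates therefore defines an injective $*$-homomorphism
\[
J:\CG(B;D)\to\rprod(B\otimes M_{d_n}).
\]
\end{nota}

\begin{lemma}\label{escape}
Let $B$ be separable and $x\in\CQ(B;D)$. Assume that $x$ vanishes in $\CQ(B)\otimes M_{d_n}$ for all $n$, and that for every $Y\subset\IN$ there is $m_Y\in\CQ(B)$ with $m_Yx=\eins_Yx$. Then $x\in\CG(B;D)$.
\end{lemma}
\begin{proof}
We use the same names for lifts of $x$ and $m_Y$. Let $I$ be the kernel of the action of $\CM(B)\otimes D$ by multipliers on $(B\otimes D)/\bigoplus_n(B\otimes M_{d_n})$. Then $\|z+I\|=\sup_b\limsup_n\|z_nb\|$, where $b$ runs through the unit ball of $B$. By the first assumption, it suffices to show that $x$ lies in the closed ideal $I+B\otimes D$.

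Suppose not, and let $(e_i)$ be an approximate unit of $B$. Then there are $\eps>0$ and contractions $b_i'\in B$ such that, with $b_i=(\eins-e_i)b_i'$, every set $N_i=\{n\mid\|x_nb_i\|>\eps\}$ is infinite. Choose distinct numbers $n_{i,l}\in N_i$ for $i,l\in\IN$. The sets $\{n_{i,l}\mid i\in\IN,\ l\in S\}$, for $S\subset\IN$, form an uncountable family $\mathcal Y$. The symmetric difference of two distinct members meets every $N_i$.

Since $(m_Y-\eins_Y)x\in B\otimes D$, each $Y\in\mathcal Y$ satisfies $\|(m_Y-\eins_Y)xb_i\|<\eps/3$ for some $i$. One $i$ works for uncountably many $Y$. There is a separable subalgebra $D_1\subset D$ with $xb_i\in B\otimes D_1$, and then all elements $m_Yxb_i$ lie in the separable algebra $B\otimes D_1$. So two distinct such sets $Y,Y'$ satisfy $\|(m_Y-m_{Y'})xb_i\|<\eps/3$. We get $\|(\eins_Y-\eins_{Y'})xb_i\|<\eps$, which is false at any coordinate in $(Y\triangle Y')\cap N_i$.
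\end{proof}

\begin{nota}\label{convention}
For unital $A$, set $\CS(A)=(A\otimes\CK)_\infty$. Given separable Hilbert spaces $\CH_n$, we regard $\rprod(A\otimes\CK(\CH_n))$ as a subalgebra of $\CS(A)$ through isometries $\CH_n\to\ell^2$. Their choice does not affect equivalence classes of $*$-homomorphisms. In particular, for $\alpha:C\to\CS(A)$ and a sequence $\mathbf N=(N_n)$ of natural numbers, we can form $\alpha\otimes\eins_{\mathbf N}:C\to\CS(A)$ by repeating the $n$-th coordinate $N_n$ times.

A sequence $\bd=(d_n)$ is called admissible if $d_{n+1}\ge2d_n$ for all $n$. Subsequences and termwise products of admissible sequences are admissible. Given such a sequence, let $D=\prod_nM_{d_n}$ and embed $\bigoplus_n\ell^2\otimes\IC^{d_n}$ isometrically into $\ell^2$. Let $\omega_n$ be the projection onto $\IC\Omega_{d_n}$. For $x_n\in A\otimes\CK$, we view $x_n\otimes\omega_n$ as an element of $A\otimes\CK\otimes M_{d_n}$ by means of the $n$-th summand $\ell^2\otimes\IC^{d_n}\subset\ell^2$.
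\end{nota}

\begin{prop}\label{iota}
For unital $A$ and admissible $\bd$, there is an injective $*$-homomorphism
\[
\iota_\bd:\CS(A)\to\CG(A\otimes\CK;D),\qquad(x_n)_n\mapsto(x_n\otimes\omega_n)_n.
\]
For every projection $q\in\CS(A)$, it maps $q\CS(A)q$ onto $\iota_\bd(q)\CQ(A\otimes\CK;D)\iota_\bd(q)$.
\end{prop}
\begin{proof}
Set $U_j=\bigoplus_m\eins\otimes u_{j,d_m}\in\CB(\ell^2)$, extended by zero, and $\bar u_j=(\bar u_{j,d_n})_n\in D$. By \ref{expanders} and \eqref{eq:gap}, the spectrum of $\frac1k\re\sum_jU_j\otimes\bar u_j$ is contained in $[-1,1-\gamma]\cup\{1\}$, and the spectral projection for $1$ is $\omega=(\eins\otimes\omega_n)_n$. Thus $\omega\in\CB(\ell^2)\otimes D$. The sequence $(x_n\otimes\omega_n)_n$ is the product of $\omega$ with the multiplier $\bigoplus_nx_n\otimes\eins_{d_n}$, so it belongs to $\CN(A\otimes\CK;D)$. Hence $\iota_\bd$ is well-defined and injective. If $(q_n)$ is a sequence of projections lifting $q$, then the corner of $\CM(A\otimes\CK)\otimes M_{d_n}$ given by $q_n\otimes\omega_n$ is $q_n(A\otimes\CK)q_n\otimes\omega_n$. This proves the last statement.
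\end{proof}

\begin{theorem}\label{left-inverse}
Let $A$ and $B$ be separable, simple and non-elementary, with $A$ unital and $B$ non-unital. Let $\Phi:\CQ(A\otimes\CK)\to\CQ(B)$ be an isomorphism and let $\bd$ be admissible.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{li1} The composition $\Psi_\bd=J\circ\Phi_D\circ\iota_\bd:\CS(A)\to\rprod(B\otimes M_{d_n})$ is a well-defined, injective $*$-homomorphism that commutes with multiplication by each $\eins_Y$.
\item\label{li2} Let $q\in\CS(A)$ be a projection and lift $\Psi_\bd(q)$ to projections $p_n$. Then there is an infinite set $Y$ such that $\Psi_\bd$ maps $\eins_Yq\CS(A)q$ onto $\eins_Y\rprod p_n(B\otimes M_{d_n})p_n$.
\item\label{li3} Assume that $B=B_0\otimes\CK$ with $B_0$ unital. View $\Psi_\bd$ as a map into $\CS(B_0)$, and let $\Theta_\bd:\CS(B_0)\to\CS(A)$ be obtained in the same way from $\Phi^{-1}$. Then $\Theta_\bd\circ\Psi_\bd\circ\alpha\sim\alpha$ for every separable, unital $C$ and every $*$-homomorphism $\alpha:C\to\CS(A)$.
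\end{enumerate}
\end{theorem}
\begin{proof}
\ref{li1}: The isomorphism $\Phi_D$ exists by \ref{isometry}. Every element in the range of $\iota_\bd$ satisfies the assumptions of \ref{escape}, where $m_Y$ is the projection onto $\bigoplus_{n\in Y}\ell^2\otimes\IC^{d_n}$. These assumptions are preserved by $\Phi_D$. So $\Phi_D\circ\iota_\bd$ takes values in $\CG(B;D)$. All three maps are injective and commute with $\eins_Y$.

\ref{li2}: The sequence $(p_n)_n$ lies in $\CN(B;D)$ and represents $P=\Phi_D(\iota_\bd(q))$. With $U_j$ as in the proof of \ref{iota}, we have $(U_j\otimes\bar u_j)\iota_\bd(q)=\iota_\bd(q)$. Let $U_j'\in\CM(B)$ be contractions lifting the images of the $U_j$ under $\Phi$. Then $\|(U'_j\otimes\bar u_{j,d_n})p_n-p_n\|\to0$. By \ref{straightening}, there are contractions $W_n\in M_{1,d_n^2}(B)$ with $\|W_n^\flat-p_n\|\to0$.

Recall that $p_n\in B\otimes M_{d_n}$ and $\|bp_n\|\to0$ for $b\in B$. Using differences of an approximate unit as in \ref{blocks}, we find inside any given infinite set an infinite subset $Y$, and a sparse family of positive contractions $(c_n)_{n\in Y}$, such that $\|c_np_n-p_n\|\to0$ along $Y$. Replace $W_n$ by $c_nW_n(p_n\otimes\eins)$. We write $\approx$ for equality up to a null sequence along $Y$. Then $W_n^\flat\approx p_n$ still holds. Since $W_n$ is a contraction, we also have
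\[
\big|(W_n^*\otimes\eins)p_n-p_n\otimes\Omega_{d_n}\big|^2\le2p_n-2\re(p_nW_n^\flat)\approx0.
\]

Given a bounded sequence $y_n\in p_n(B\otimes M_{d_n})p_n$, let $m=\sum_{n\in Y}W_n(y_n\otimes\eins)W_n^*$, which is the sum of a sparse family. Then
\[
p_nmp_n\approx p_nc_nmc_np_n\approx p_n\big(W_n(y_n\otimes\eins)W_n^*\otimes\eins\big)p_n\approx y_n.
\]
So $J$ maps $\eins_YP\CQ(B;D)P$ onto $\eins_Y\rprod p_n(B\otimes M_{d_n})p_n$. Now apply \ref{iota}.

\ref{li3}: Keep the above notation, with $q=\alpha(\eins)$. Let $\iota'_\bd$ be the map from \ref{iota} for $B_0$. There are isometries $V_n:\ell^2\otimes\IC^{d_n}\otimes\IC^{d_n}\to\ell^2$ with pairwise orthogonal ranges such that $\iota'_\bd(J(y))$ has coordinates $V_n^\flat y_nV_n^{\flat*}$ for all $y\in\CG(B;D)$. As $\|V_n^*a_0\|\to0$, we may shrink $Y$ so that $(W_nV_n^*)_{n\in Y}$ is sparse. Its sum $m$ satisfies $(m\otimes\eins)V_n^\flat=W_n^\flat\approx p_n$. Hence
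\[
u=\eins_Y\,m\,\iota'_\bd(J(P))\in\CG(B;D)
\]
has coordinates $u_n\approx p_nV_n^{\flat*}$. This partial isometry implements the equivalence
\[
\eins_Y\,\iota_\bd'\circ\Psi_\bd\circ\alpha\sim\eins_Y\,\Phi_D\circ\iota_\bd\circ\alpha.
\]
The range projection of $\Phi_D^{-1}(u)$ is $\eins_Y\iota_\bd(q)$, so $\Phi_D^{-1}(u)$ lies in the ideal $\CG(A\otimes\CK;D)$. Applying $J\circ\Phi_D^{-1}$, we get
\[
\eins_Y\,\Theta_\bd\circ\Psi_\bd\circ\alpha\sim\eins_Y\,J\circ\iota_\bd\circ\alpha\sim\eins_Y\alpha.
\]
Since $Y$ can be found inside any infinite set, \ref{subsequences} completes the proof.
\end{proof}

\begin{rem}\label{choices}
Two embeddings of $\bigoplus_n\ell^2\otimes\IC^{d_n}$ into $\ell^2$ differ by a partial isometry $s\in\CB(\ell^2)$, and $s\,\iota_\bd(\alpha(\eins))$ lies in $\CG(A\otimes\CK;D)$. So the equivalence class of $\Psi_\bd\circ\alpha$ does not depend on this choice. Moreover, the maps $\Phi_D$ are natural with respect to $*$-homomorphisms in the variable $D$. In particular, restricting $\Psi_\bd\circ\alpha$ to a subsequence gives, up to equivalence, the map obtained from the corresponding subsequences of $\bd$ and $\alpha$.
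\end{rem}

\section{Applications}

\subsection{The Calkin algebra}
Here only one inequality from \ref{isometry} is available. We play it against the fact that compact projections have finite rank.

\begin{proof}[Proof of Theorem A]
Let $\Phi:\CQ(B)\to\CQ(\CK)$ be an isomorphism. Then $B$ is non-unital. Suppose that $B$ is non-elementary, and let it act irreducibly on $\CH$. Choose $f_n$ and $C_n$ as in \ref{sparse}, and set $d_n=2^n$. By \ref{simple} and functional calculus, there are completely positive, contractive, order zero maps $\phi_n:M_{d_n}\to C_n$ such that $\phi_n(\eins)$ acts as a unit on a non-zero element of $B$. The space $\CH_n$ of vectors fixed by $\phi_n(\eins)$ is then infinite-dimensional, and $\phi_n$ restricts to a unital representation of $M_{d_n}$ on it.

Let $U_j=\sum_m\phi_m(u_{j,d_m})\in\CM(B)$, and let $U_j'\in\CB(\ell^2)$ be a contraction lifting its image under $\Phi$. Set
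\[
X_n=\frac1k\re\sum_jU_j\otimes\bar u_{j,d_n},\qquad X'_n=\frac1k\re\sum_jU'_j\otimes\bar u_{j,d_n}.
\]
Applying $\phi_m\otimes\id$ to \eqref{eq:gap} for each $m\neq n$, we see that $X_n\le1-\gamma$ in $\CQ(B)\otimes M_{d_n}$. So $X_n'\le1-\gamma$ modulo the compact operators. Therefore the spectral subspace $E_n\subset\ell^2\otimes\IC^{d_n}$ of $X_n'$ for $(1-\gamma/2,1]$ is finite-dimensional.

Now choose $N_n>2\dim E_n$. Find a copy of $\IC^{d_n}\otimes\IC^{N_n}$ in $\CH_n$ on which $\phi_n(x)$ acts as $x\otimes\eins$. By \ref{simple}, there are contractions $v_{j,n}\in B$ acting on it as $\eins\otimes u_{j,N_n}$. Let $V_j=\sum_nf_nv_{j,n}f_n$, and let $V_j'\in\CB(\ell^2)$ be a contraction lifting its image under $\Phi$. Set
\[
Z_n=\frac1k\re\sum_jV_j\otimes\bar u_{j,N_n},\qquad Z'_n=\frac1k\re\sum_jV'_j\otimes\bar u_{j,N_n}.
\]
With $D=\prod_nM_{d_n}\otimes M_{N_n}$, these sequences define self-adjoint contractions $X,Z\in\CM(B)\odot D$ and $X',Z'\in\CB(\ell^2)\odot D$. The unit vector $\Omega_{d_n}\otimes\Omega_{N_n}$ in $\CH_n\otimes\IC^{d_n}\otimes\IC^{N_n}$ is fixed by $X_n$, $Z_n$ and $f_n$. As $\|bf_n\|\to0$ for $b\in B\otimes D$, we get $\|2+X+Z\|_\ess=4$. By \ref{isometry}, the positive element $2+X'+Z'$ has norm $4$.

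So there are $n$ and a unit vector $\xi\in(\ell^2\otimes\IC^{d_n})\otimes\IC^{N_n}$ such that both $\langle X'_n\xi,\xi\rangle$ and $\langle Z_n'\xi,\xi\rangle$ exceed $1-\gamma/200$. By the first inequality, $\xi$ is within $1/10$ of $E_n\otimes\IC^{N_n}$. Every vector in this subspace has Schmidt rank at most $\dim E_n<N_n/2$. This contradicts the second inequality, by \ref{schmidt}. Hence $B$ is elementary. Being $\sigma$-unital and non-unital, it is isomorphic to $\CK$.
\end{proof}

\subsection{Permanence properties}

\begin{theorem}\label{permanence}
Let $A$ and $B$ be separable and simple, with $A$ unital and infinite-dimensional. Assume that $\CQ(A\otimes\CK)\cong\CQ(B)$. Then there are non-zero, unital corners $E_n$ of matrix algebras over $B$ with $A_\infty\cong\rprod E_n$. In particular, there is a sequentially split $*$-homomorphism $A\to\rprod E_n$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
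\item\label{p1} If $B$ has real rank zero or stable rank one, then so does $A$.
\item\label{p2} If $A$ is purely infinite, then so is $B$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem A, the algebra $B$ is non-elementary. Apply \ref{left-inverse}\ref{li2} to the constant projection $q=\eins\otimes e_{11}$ and enumerate $Y$. This gives an isomorphism $A_\infty\cong\rprod E_n$ that respects restriction to subsequences. Thus only finitely many $E_n$ vanish, and we discard them. The inverse of this isomorphism is an approximate left-inverse for its restriction to $A$.

\ref{p1}: Both properties pass to matrix algebras, corners, products and quotients, and hence to $\rprod E_n$. By \cite[2.9]{BS}, they pass from the target of a sequentially split $*$-homomorphism to its domain, and separability is not needed for this.

\ref{p2}: Suppose that no $E_n$ is purely infinite. Since $E_n$ is simple, unital and different from $\IC$, it contains a positive element $b_n$ of norm one such that $\|x^*b_nx-\eins\|\ge1$ for all $x\in E_n$. The element of $A_\infty$ corresponding to $(b_n)_n$ is represented by positive elements $a_n$ with $\|a_n\|\to1$. As $A$ is simple and purely infinite, there is a bounded sequence $(x_n)$ in $A$ with $x_n^*a_nx_n\to\eins$. Transferring it to $\rprod E_n$ gives a contradiction. So some $E_n$ is purely infinite, and $B$ is stably isomorphic to it by \cite{Brown}.
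\end{proof}

\subsection{$\CO_\infty$-stable \cstar-algebras}
In \ref{comparison} and \ref{constant}, we let $A$ and $B$ be separable, unital, simple and $\CO_\infty$-stable, and we fix an isomorphism $\Phi:\CQ(A\otimes\CK)\to\CQ(B\otimes\CK)$. Let $\Psi_\bd:\CS(A)\to\CS(B)$ and $\Theta_\bd:\CS(B)\to\CS(A)$ be the maps from \ref{left-inverse}. We omit the composition sign, and $C$ always denotes a separable, unital \cstar-algebra.

For every $N$, the algebra $A$ contains $N$ isometries with orthogonal ranges that commute arbitrarily well with a given finite subset of $A\otimes\CK$. Using such isometries in each coordinate, we get
\begin{equation}\label{eq:absorb}
\alpha\otimes\eins_{\mathbf N}\precsim\alpha\quad\text{for all $\alpha:C\to\CS(A)$ and all sequences $\mathbf N$.}
\end{equation}
The same holds for $B$.

\begin{lemma}\label{comparison}
Let $\alpha:C\to\CS(A)$ be a $*$-homomorphism and let $\bd,\bd'$ be admissible. Then $\Psi_{2\bd}\alpha\sim\Psi_\bd\alpha$ and $\Psi_\bd\alpha\precsim\Psi_{\bd'}\alpha$.
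\end{lemma}
\begin{proof}
We use \ref{choices} and the identity $\Omega_{dd'}=\Omega_d\otimes\Omega_{d'}$.

Let $\CH=\bigoplus_n\ell^2\otimes\IC^{d_n}$. Construct $\iota_{2\bd}$ on $\CH\otimes\IC^2$ and $\iota_\bd$ on $\CH\otimes e_1$. The partial isometry in $M_2\otimes M_2$ that sends $\Omega_2$ to $e_1\otimes e_1$ defines an element of $\CB(\CH\otimes\IC^2)\otimes D\otimes M_2$. It conjugates $\iota_{2\bd}(x)$ to $\iota_\bd(x)\otimes e_{11}$ for all $x$. Since $\Phi_{D\otimes M_2}=\Phi_D\otimes\id$, the first statement follows.

For the second, let $\hat D=\prod_nM_{d_n}\otimes M_{d_n'}$, and let $\sigma:\CQ(\,\cdot\,;D)\to\CQ(\,\cdot\,;\hat D)$ be induced by the first-factor embeddings. Construct both $\iota_{\bd\bd'}\alpha$ and $\iota_\bd(\alpha\otimes\eins_{\bd'})$ on $\bigoplus_n\ell^2\otimes\IC^{d_n}\otimes\IC^{d_n'}$. With $P=\iota_{\bd\bd'}\alpha(\eins)$, we have
\[
\iota_{\bd\bd'}\alpha(c)=P\cdot\sigma\iota_\bd(\alpha(c)\otimes\eins_{\bd'})\cdot P\quad\text{for all }c\in C.
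\]
Apply $J\Phi_{\hat D}$, and note that $\Phi_{\hat D}\sigma=\sigma\Phi_D$ and $J\sigma=J\otimes\eins_{\bd'}$. Using \eqref{eq:absorb} for $B$ and for $A$, we obtain
\begin{equation}\label{eq:product}
\Psi_{\bd\bd'}\alpha\precsim\big(\Psi_\bd(\alpha\otimes\eins_{\bd'})\big)\otimes\eins_{\bd'}\precsim\Psi_\bd\alpha.
\end{equation}
The left-inverses allow us to reverse this relation. Set $\beta=\Psi_{\bd\bd'}\alpha$. By \ref{left-inverse}\ref{li3}, and by \eqref{eq:product} for $\Phi^{-1}$, we have $\alpha\sim\Theta_{\bd\bd'}\beta\precsim\Theta_\bd\beta$. Hence
\[
\Psi_\bd\alpha\precsim\Psi_\bd\Theta_\bd\beta\sim\beta=\Psi_{\bd\bd'}\alpha\precsim\Psi_{\bd'}\alpha,
\]
where the last step is \eqref{eq:product} with $\bd$ and $\bd'$ exchanged.
\end{proof}

The next proof combines two known devices. One is to turn a chain of equivalences into a single stable equivalence, as in \cite{Dadarlat}. The other is to obtain a $*$-homomorphism from invariance under reindexing, as in \cite{Phillips,Gabe}.

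\begin{prop}\label{constant}
Let $\bd=(2^n)_n$ and let $\kappa:C\to A\otimes\CK\subset\CS(A)$ be a $*$-homomorphism. Then $\Psi_\bd\kappa$ is equivalent to a $*$-homomorphism $C\to B\otimes\CK\subset\CS(B)$.
\end{prop}
\begin{proof}
Represent $\Psi_\bd\kappa$ by maps $\psi_n:C\to p_n(B\otimes\CK)p_n$, where $p_n=\psi_n(\eins)$ is a projection. Since $\kappa$ is constant, \ref{choices} and \ref{comparison} give
\begin{equation}\label{eq:reindex}
(\psi_{n+1})_n\sim(\psi_n)_n\qquad\text{and}\qquad(\psi_{i_l})_l\precsim(\psi_{n_l})_l
\end{equation}
for all strictly increasing sequences $(i_l)$ and $(n_l)$.

Let $n_1<m_1<n_2<m_2<\dots$, and consider the following $*$-homomorphisms from $C$ to $\CS(B)$:
\[
\alpha=(\psi_{n_l})_l,\quad\beta=(\psi_{m_l})_l,\quad\rho=\Big(\bigoplus_{i=n_l}^{m_l-1}\psi_i\Big)_l,\quad\rho'=\Big(\bigoplus_{i=n_l}^{m_l-1}\psi_{i+1}\Big)_l.
\]
We claim that $\alpha\sim\beta$. Taking direct sums of the partial isometries from the first relation in \eqref{eq:reindex}, we get $\rho\sim\rho'$. Thus $\alpha\oplus\rho\sim\alpha\oplus\rho'\sim\beta\oplus\rho$. For a finite set $F\subset C$, we also have
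\[
\max_{n_l\le i<m_l}\ \inf_{\|v\|\le1}\ \max_{c\in F}\|v^*\psi_{n_l}(c)v-\psi_i(c)\|\longrightarrow0,
\]
by the second relation in \eqref{eq:reindex}, applied to indices $i_l$ attaining the maximum. Taking direct sums again and letting $F$ grow, we get $\rho\precsim\alpha\otimes\eins_{\mathbf N}$ with $N_l=m_l-n_l$. So $\rho\precsim\alpha$ by \eqref{eq:absorb}. Moreover, $\alpha\precsim\beta\precsim\alpha$ by \eqref{eq:reindex}.

Let $\theta=\alpha\oplus\beta\oplus\rho$, and let $E$ be the relative commutant of $\theta(C)$ in $\theta(\eins)\CS(B)\theta(\eins)$. Write $e_\alpha,e_\beta\in E$ for the units of the first two summands. By \eqref{eq:absorb} we have $\theta\oplus\theta\precsim\alpha\precsim\beta$, so $e_\alpha$ and $e_\beta$ are full and properly infinite in $E$. They have the same class in $K_0(E)$, because $\alpha\oplus\rho\sim\beta\oplus\rho$. By Cuntz's theorem \cite{Cuntz}, \cite[4.1.4]{Rordam}, full, properly infinite projections with the same $K_0$-class are Murray--von Neumann equivalent. This proves the claim.

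The sequences $(n_l)$ and $(m_l)$ were arbitrary. Hence for every finite $F\subset C$ and $\eps>0$, there is $N$ such that for all $n,m\ge N$ some $v\in B\otimes\CK$ satisfies
\begin{equation}\label{eq:cauchy}
v^*v=p_m,\qquad vv^*=p_n,\qquad\max_{c\in F}\|v\psi_m(c)v^*-\psi_n(c)\|<\eps.
\end{equation}
Let $F_1\subset F_2\subset\dots$ be finite sets whose union is a dense $\mathbb Q[i]$-$*$-subalgebra of $C$. Choose increasing indices $N_l$ for $(F_l,2^{-l})$, and choose $v_l$ as in \eqref{eq:cauchy} for $n=N_l$ and $m=N_{l+1}$. The limit
\[
\phi(c)=\lim_{l\to\infty}v_1\cdots v_l\,\psi_{N_{l+1}}(c)\,v_l^*\cdots v_1^*
\]
exists on $\bigcup_lF_l$ and extends to a $*$-homomorphism $\phi:C\to B\otimes\CK$. By \eqref{eq:cauchy}, we have $\phi\sim(\psi_n)_n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
A simple, $\CO_\infty$-stable \cstar-algebra is purely infinite \cite[4.1.10]{Rordam}. A separable, simple, purely infinite \cstar-algebra is unital or stable \cite{Zhang}. So $A\cong A_0\otimes\CK$ for a unital corner $A_0$ of $A$, by \cite{Brown}. By \ref{permanence}\ref{p2}, the algebra $B$ is purely infinite, and so $B\cong B_0\otimes\CK$ for a unital corner $B_0$ of $B$. Farah and Szab\'o \cite{FS} proved that a separable \cstar-algebra $E$ is $\CO_\infty$-stable if and only if every separable subalgebra of $\CQ(E\otimes\CK)$ is contained in a separable, $\CO_\infty$-stable one. Hence both $A_0$ and $B_0$ are $\CO_\infty$-stable.

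Let $\Psi:\CS(A_0)\to\CS(B_0)$ and $\Theta:\CS(B_0)\to\CS(A_0)$ be the maps from \ref{left-inverse} for $\bd=(2^n)_n$, and identify $A_0$ with $A_0\otimes e_{11}$. By \ref{constant}, there is a $*$-homomorphism $\phi:A_0\to B_0\otimes\CK$ with $\Psi|_{A_0}\sim\phi$. Set $B_1=\phi(\eins)(B_0\otimes\CK)\phi(\eins)$. By \ref{left-inverse}\ref{li3}, we have $\Theta\phi\sim\Theta\Psi|_{A_0}\sim\id_{A_0}$. In other words, $\phi:A_0\to B_1$ is sequentially split, and $\Theta|_{B_1}$ is equivalent to an approximate left-inverse.

By \ref{constant} for $\Phi^{-1}$, there is a $*$-homomorphism $\chi:B_1\to A_0\otimes\CK$ with $\Theta|_{B_1}\sim\chi$. Then $\chi\phi\sim\id_{A_0}$. In particular, $\chi(\eins)$ is equivalent to $\eins\otimes e_{11}$ in $\CS(A_0)$, and hence in $A_0\otimes\CK$. After conjugating, we may assume that $\chi$ is a unital map into $A_0$. Using \ref{left-inverse}\ref{li3} for $\Phi^{-1}$, we also get
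\[
\phi\chi\sim\Psi\chi\sim\Psi\Theta|_{B_1}\sim\id_{B_1}.
\]
All these maps are unital, so the equivalences $\chi\phi\sim\id_{A_0}$ and $\phi\chi\sim\id_{B_1}$ are implemented by unitaries in $(A_0)_\infty$ and $(B_1)_\infty$. Thus $\chi\phi$ and $\phi\chi$ are approximately inner. Elliott's intertwining argument \cite[2.3.4]{Rordam} gives $A_0\cong B_1$. By \cite{Brown}, we conclude that $A\cong B_1\otimes\CK\cong B_0\otimes\CK\cong B$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAP} C.~A. Akemann, J. Anderson, G.~K. Pedersen, \emph{Excising states of \cstar-algebras}, Canad. J. Math. 38 (1986).
\bibitem{BS} S. Barlak, G. Szab\'o, \emph{Sequentially split $*$-homomorphisms between \cstar-algebras}, Internat. J. Math. 27 (2016).
\bibitem{Brown} L.~G. Brown, \emph{Stable isomorphism of hereditary subalgebras of \cstar-algebras}, Pacific J. Math. 71 (1977).
\bibitem{CF} S. Coskey, I. Farah, \emph{Automorphisms of corona algebras, and group cohomology}, Trans. Amer. Math. Soc. 366 (2014).
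\bibitem{Cuntz} J. Cuntz, \emph{$K$-theory for certain \cstar-algebras}, Ann. of Math. 113 (1981).
\bibitem{Dadarlat} M. Dadarlat, \emph{Approximately unitarily equivalent morphisms and inductive limit \cstar-algebras}, $K$-Theory 9 (1995).
\bibitem{Elliott} G.~A. Elliott, \emph{Derivations of matroid \cstar-algebras, II}, Ann. of Math. 100 (1974).
\bibitem{Farah} I. Farah, \emph{Calkin algebra, Kazhdan's property (T), strongly self-absorbing \cstar-algebras}, Proc. Lond. Math. Soc. 127 (2023), arXiv:2208.12301.
\bibitem{FGVV} I. Farah, S. Ghasemi, A. Vaccaro, A. Vignati, \emph{Corona rigidity}, arXiv:2201.11618.
\bibitem{FS} I. Farah, G. Szab\'o, \emph{Coronas and strongly self-absorbing \cstar-algebras}, arXiv:2411.02274.
\bibitem{Gabe} J. Gabe, \emph{A new proof of Kirchberg's $\CO_2$-stable classification}, J. Reine Angew. Math. 761 (2020).
\bibitem{Haagerup} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975).
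\bibitem{Hastings} M.~B. Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).
\bibitem{KR} E. Kirchberg, M. R{\o}rdam, \emph{Non-simple purely infinite \cstar-algebras}, Amer. J. Math. 122 (2000).
\bibitem{MT} V. Manuilov, K. Thomsen, \emph{On the lack of inverses to \cstar-extensions related to property T groups}, Canad. Math. Bull. 50 (2007).
\bibitem{MV} P. McKenney, A. Vignati, \emph{Forcing axioms and coronas of \cstar-algebras}, J. Math. Log. 21 (2021).
\bibitem{Phillips} N.~C. Phillips, \emph{A classification theorem for nuclear purely infinite simple \cstar-algebras}, Doc. Math. 5 (2000).
\bibitem{PW} N.~C. Phillips, N. Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. 139 (2007).
\bibitem{Pisier} G. Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. 16 (2014).
\bibitem{Rordam} M. R{\o}rdam, \emph{Classification of nuclear, simple \cstar-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
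\bibitem{Vignati} A. Vignati, \emph{Rigidity conjectures for continuous quotients}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{Wassermann} S. Wassermann, \emph{\cstar-algebras associated with groups with Kazhdan's property T}, Ann. of Math. 134 (1991).
\bibitem{Zhang} S. Zhang, \emph{Certain \cstar-algebras with real rank zero and their corona and multiplier algebras, I}, Pacific J. Math. 155 (1992).
\end{thebibliography}

\end{document}
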